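\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,mathrsfs,amsthm}

\newcommand{\ci}[1]{\mathscr{#1}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\renewcommand{\H}{\mathbf{H}}
\newcommand{\de}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\Q}{\mathscr{Q}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\N}[1]{\left\lVert#1\right\rVert}
\newcommand{\jap}{\langle\xi\rangle}
\newcommand{\ba}{{\bar\alpha}}
\newcommand{\bb}{{\bar\beta}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\title{Blow-up and unbounded volume for the CR Yamabe problem in every dimension $2n+1\ge27$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For every $n\ge13$ we construct smooth strictly convex hypersurfaces of $\C^{n+1}$, arbitrarily close to the sphere, on which the CR Yamabe equation has blowing-up sequences of solutions with any number of bubbles, and therefore solutions of arbitrarily large volume. The same holds for small deformations of any compact CR manifold of these dimensions which has positive CR Yamabe constant and is spherical on an open set. The proof combines the Lyapunov-Schmidt method with an exact formula for the second variation of the reduced energy along integrable deformations.
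\end{abstract}

\section{Introduction}
Once the Yamabe problem had been solved, attention turned to the compactness of its set of solutions on manifolds other than the round sphere. The answer depends on the dimension. Khuri, Marques and Schoen \cite{KMS} proved compactness up to dimension $24$, given the positive mass theorem. Brendle \cite{B} and Brendle and Marques \cite{BM} found smooth counterexamples in all higher dimensions, and Gong and Li \cite{GL} showed that in those dimensions even the volume of the solutions can be unbounded.

\vspace{3mm}

On a compact strictly pseudoconvex CR manifold $(M,J)$ of dimension $2n+1$, with contact form $\theta$, the form $u^{2/n}\theta$ has Webster curvature $n(n+1)$ exactly when
\begin{equation}\label{Yamabe}
 L_Ju=n(n+1)u^{1+\frac2n},\qquad u>0,
\end{equation}
where $L_J$ is the conformal sublaplacian. The existence theory is due to Jerison and Lee \cite{JL1,JL2,JL3}, Gamara \cite{G}, and Gamara and Yacoub \cite{GY}. The entire solutions on the Heisenberg group, which are the possible blow-up profiles, have been classified in \cite{CLMR} for $n=1$ and in \cite{Li} for $n\ge2$.

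Compactness for \eqref{Yamabe} was proved by Afeltra \cite{A} for $n=1$ and by Afeltra, Ho and Pinamonti \cite{AHP} for $n=2$, in both cases assuming that the pseudohermitian mass is positive. In the opposite direction, Afeltra and Pinamonti \cite{AP} gave a non-standard CR structure on $S^3$ with a sequence of solutions whose maxima diverge, and an equivariant version appears in \cite{AHP}. These solutions consist of a single bubble. Their construction is based on the negative mass of the Rossi spheres \cite{CMY}, which is tied to the lack of embeddability in dimension three. In fact, embeddable three-dimensional structures other than the standard sphere have a compact set of solutions \cite{A}.

\vspace{3mm}

To our knowledge there was no counterexample for any $n\ge2$, no embeddable one, and none with unbounded volume. We obtain all three.

\begin{theorem}\label{Main}
 Let $n\ge13$, and let $(M,J_0)$ be a compact connected strictly pseudoconvex CR manifold of dimension $2n+1$ with positive CR Yamabe constant, spherical on a nonempty open set $\Omega$. Every $C^\infty$ neighborhood of $J_0$ contains a smooth CR structure $J$, with the same Levi distribution and equal to $J_0$ outside $\Omega$, with the following property. For every integer $m\ge1$, equation \eqref{Yamabe} has a sequence of smooth solutions $u_k$ such that
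 $$\max u_k\to\infty,\qquad \int_Mu_k^{2+\frac2n}\,\theta\wedge d\theta^n\to m\operatorname{Vol}(S^{2n+1}).$$
 In particular, the contact forms of Webster curvature $n(n+1)$ on $(M,J)$ have unbounded volume.
\end{theorem}

\begin{corollary}\label{Sphere}
 For every $n\ge13$ there are smooth strictly convex hypersurfaces of $\C^{n+1}$, arbitrarily $C^\infty$-close to the unit sphere and not CR equivalent to it, for which the conclusion of Theorem \ref{Main} holds.
\end{corollary}

As in \cite{B,BM}, we insert rescaled polynomial perturbations in a sequence of disjoint balls and perform a Lyapunov-Schmidt reduction (see \cite{AM}). In the CR setting the perturbation must be integrable, so we obtain it by moving a hypersurface. We then show that the second variation of the reduced energy is an explicit multiplier on spherical harmonics (Proposition \ref{SecondVariation}). Its derivative under dilations, the analogue of the Pohozaev form of \cite{KMS}, becomes a sum over a lattice, and we prove that this sum takes negative values for $n\ge13$. Finally, rather than looking for nondegenerate critical points, we keep the bubbles fixed and adjust the polynomials until all the Lagrange multipliers vanish.

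We do not prove that the bound $n\ge13$ is optimal, and our method does not apply to $n=1$. A numerical evaluation for $n=12$, which is not a proof and is not included here, found no negative direction in the class of polynomials that we use. We conjecture that compactness holds for $2\le n\le12$ away from the standard sphere. A proof would presumably need a CR positive mass theorem, which is open in that generality (see \cite{AHP}).

\section{Preliminaries}
We refer to \cite{DT} for the basic notions. In a unitary frame, $d\theta=i\theta^\alpha\wedge\theta^\ba$ and
$$L_Ju=-\left(2+\tfrac2n\right)(u_{\alpha\ba}+u_{\ba\alpha})+Ru,$$
with summation over repeated indices. Integrals are taken with respect to $\theta\wedge d\theta^n$. We set $\gamma=1+\frac2n$ and $r_n=n(n+1)$, and we assume $n\ge13$ throughout.

The Heisenberg group $\H^n=\C^n\times\R$ has the product $(z,t)(z',t')=(z+z',t+t'+2\operatorname{Im}z\cdot\bar z')$. Its standard structure $J_0$ and its contact form are given by
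$$Z_\alpha=\de_{z_\alpha}+i\bar z_\alpha\de_t,\qquad T=\de_t,\qquad\theta=dt+i(z_\alpha d\bar z_\alpha-\bar z_\alpha dz_\alpha).$$
We write $\delta_\lambda(z,t)=(\lambda z,\lambda^2t)$, and $\jap=1+|\xi|$ where $|\xi|$ is the Kor\'anyi norm. The symbols $B_r(\xi)$ and $\nabla$ denote Kor\'anyi balls and the horizontal gradient. Let $X=\{u\in L^{\gamma+1}(\H^n):\nabla u\in L^2\}$, with norm $\N{\nabla u}_{L^2}$.

A \emph{similarity} is a map $g(\xi)=\xi_0\cdot\delta_{1/\lambda}\xi$, denoted by $g=(\xi_0,\lambda)$. It acts on conformal factors $u$ and on deformation potentials $f$ by
$$g_*u=\lambda^nu\circ g^{-1},\qquad g^*f=\lambda^2f\circ g.$$
If $Y$ generates a one-parameter group $g_s$ of similarities, we put $Yf=\frac{d}{ds}\big|_0g_s^*f$. The Lie algebra has dimension $2n+2$. It is spanned by $Y_0$, which multiplies a homogeneous function of degree $d$ by $\frac{d-2}2$, by $Y_1=\de_t$, and by
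$$Y_c=\de_c+2\operatorname{Im}(c\cdot\bar z)\de_t,\qquad c\in\C^n,$$
where $\de_c$ is the real directional derivative in $z$.

Let $\sigma=\frac12(1+|z|^2-it)$. The Cayley transform $(\zeta',\omega)=(z/\sigma,1-1/\sigma)$ identifies $\H^n$ with $S^{2n+1}$ minus a point. The standard form $\theta_S=i\zeta_jd\bar\zeta_j$ corresponds to $U^{2/n}\theta$, where
$$U=(2|\sigma|^2)^{-n/2},\qquad L_{J_0}U=r_nU^\gamma.$$
The functions $U_Y=\frac d{ds}\big|_0g_{s*}U$ satisfy $|U_Y|\lesssim U$, and $|\nabla^jU|+|\nabla^jU_Y|\lesssim\jap^{-2n-j}$.

Let $\ci H_{p,q}$ be the space of spherical harmonics of bidegree $(p,q)$. The conformal sublaplacian of $\theta_S$ acts on it as $\frac{n+1}n(2p+n)(2q+n)$. Hence the linearized operator $\ci L=L_{J_0}-\gamma r_nU^{\gamma-1}$ corresponds on the sphere to multiplication by
\begin{equation}\label{Spectrum}
 \frac{4(n+1)}nD_{pq},\qquad D_{pq}=pq+\frac n2(p+q-1).
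\end{equation}
So $\ci L:X\to X'$ is Fredholm, and its kernel corresponds to $\ci H_{1,0}\oplus\ci H_{0,1}$ and consists of the $U_Y$ (compare \cite[Lemma 5]{MU}).

\subsection{Integrable deformations}
For a real function $f\in C_c^\infty(\H^n)$, consider the embedding
\begin{equation}\label{Embedding}
 (z,t)\mapsto(z,\,t+i|z|^2+if(z,t))\in\C^{n+1}.
\end{equation}
The induced CR structure is generated by $Z_\alpha+c_\alpha T$, with $c_\alpha=iZ_\alpha f/(1-iTf)$. Its Levi distribution is the kernel of $\theta_f=\theta-c_\alpha dz_\alpha-\bar c_\alpha d\bar z_\alpha$.

For small $f$ we bring this distribution back to $\ker\theta$ by the usual proof of Gray's stability theorem. Let $V_s\in\ker\theta_{sf}$ be the vector field such that $\de_s\theta_{sf}+\iota_{V_s}d\theta_{sf}$ vanishes on $\ker\theta_{sf}$. We define $J_f$ as the pull-back of the induced structure by the time-one flow of $V_s$.

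Then $J_f$ is an integrable strictly pseudoconvex structure on $\ker\theta$. It equals $J_0$ outside the support of $f$, it depends continuously on $f$ in the $C^\infty$ topology, and $g^*J_f=J_{g^*f}$ for every similarity $g$. If the restriction of $f$ to a ball has compact support, then the flow preserves that ball, so there $J_f$ depends only on this restriction.

Since $V_0=-\frac12(Z_\bb f\,Z_\beta+Z_\beta f\,Z_\bb)$, the first variation of the frame along $J_{sf}$ is
\begin{equation}\label{FirstVariation}
 \dot Z_\alpha=iZ_\alpha f\,T+[V_0,Z_\alpha]\equiv\tfrac12(Z_\alpha Z_\beta f)Z_\bb\pmod{T^{1,0}}.
\end{equation}

Keeping $\theta$ fixed, write
$$A^f(u,v)=\int u(L_{J_f}-L_{J_0})v=\int h^f(\nabla u,\nabla v)+R^fuv.$$
For $j=1,2$ let $h_j^f$, $R_j^f$, $A_j^f$ be the coefficients of $s^j$ in the Taylor expansions of $h^{sf}$, $R^{sf}$, $A^{sf}$. The functions $h_j^f$ and $R^f_j$ are differential expressions in $f$, homogeneous of degree $j$, so they are defined for every smooth $f$.

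Let $\ci P$ be the space of real polynomials on $\H^n$ of degree at most $12$, where $t$ has degree $2$. It is invariant under similarities. Fix $\chi\in C_c^\infty(B_4(0))$ with $0\le\chi\le1$ and $\chi=1$ on $B_3(0)$, and put $\chi_\varrho=\chi\circ\delta_{1/\varrho}$.

\begin{lemma}\label{Taylor}
 Let $F$ lie in a bounded subset of $\ci P$, let $\varrho\ge1$, and let $f=\chi_\varrho F$. Then
 $$|h_j^f|+\jap^2|R_j^f|\lesssim\jap^{10j},\qquad j=1,2.$$
 The same bounds hold for $F$ and, outside $B_{3\varrho}(0)$, for $(\chi_{\varrho'}-\chi_\varrho)F$ with $\varrho'>\varrho$. If $\e\varrho^{10}$ is small enough, then
 $$|h^{\e f}-\e h^f_1-\e^2h^f_2|+\jap^2|R^{\e f}-\e R_1^f-\e^2R_2^f|\lesssim\e^3\jap^{30}.$$
\end{lemma}

\begin{proof}
 There is an $N$ such that, for $f$ small in $C^N(B_1(0))$, the values $h^{sf}(0)$ and $R^{sf}(0)$ depend only on $f|_{B_1(0)}$. By smooth dependence for ordinary differential equations, their $j$-th derivatives in $s\in[0,1]$ are $O(\N f_{C^N(B_1(0))}^j)$ for $j\le3$. Given $\xi$, take $g=(\xi,1/\jap)$. For each of the functions in the statement, $\N{g^*f}_{C^N(B_1(0))}\lesssim\jap^{10}$. The claims follow from Taylor's formula and $g^*J_f=J_{g^*f}$.
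\end{proof}

Since $n>10$, we have
\begin{equation}\label{Integrable}
 \jap^{10}\jap^{-2n-1}\in L^2,\qquad\jap^{8}\jap^{-2n}\in L^{\frac{\gamma+1}\gamma}.
\end{equation}
Thus, for $F\in\ci P$, the functionals $A_1^F(U,\cdot)$ and $A_1^F(U_Y,\cdot)$ belong to $X'$, and the integrals $A_2^F(U,U)$ and $A_2^F(U,U_Y)$ converge absolutely.

\section{Lyapunov-Schmidt method}
Let $f$ belong to $C_c^\infty(\H^n)$ or to $\ci P$. We regard $\hat f=U^{2/n}f$ as a function on the sphere, and call $\hat f_{pq}$ its component in $\ci H_{p,q}$. Put
$$a_{pq}=p(p-1)(q+n)(q+n+1).$$
The following Proposition is proved in Appendix \ref{AppA}.

\begin{proposition}\label{SecondVariation}
 We have $A_1^f(U,U_Y)=0$ for every $Y$. Hence there is a unique $\psi^f\in X$ with $\ci L\psi^f=-A_1^f(U,\cdot)$ and $\int U^{\gamma-1}U_Y\psi^f=0$ for every $Y$. Moreover
 \begin{equation}\label{FormulaQ}
  \Q(f):=-A_2^f(U,U)-A_1^f(U,\psi^f)=\frac n{n+1}\sum_{p,q\ge2}\frac{a_{pq}a_{qp}}{D_{pq}}\N{\hat f_{pq}}_{L^2}^2.
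 \end{equation}
\end{proposition}

We also write $\Q(\cdot,\cdot)$ for the associated symmetric bilinear form.

\begin{lemma}\label{Derivative}
 For $F\in\ci P$ and $\psi=\psi^F$,
 $$A_2^F(U,U_Y)+A_1^F(\psi,U_Y)-\frac{\gamma(\gamma-1)}2r_n\int U^{\gamma-2}U_Y\psi^2=-\Q(F,YF).$$
\end{lemma}

\begin{proof}
 Let $U_g=g_*U$, let $\ci L_g$ be the linearized operator at $U_g$, and let $\psi_g=g_*\psi^{g^*F}$. Then $\ci L_g\psi_g=-A_1^F(U_g,\cdot)$. The operator, the right-hand side and the orthogonality conditions are $C^1$ in $g$, and therefore so is $\psi_g\in X$. By equivariance,
 $$-\Q(g^*F)=A_2^F(U_g,U_g)+2A_1^F(U_g,\psi_g)+\langle\ci L_g\psi_g,\psi_g\rangle.$$
 Differentiate along $g_s$ at $s=0$. The terms containing the derivative of $\psi_g$ cancel, and what remains is twice the stated identity.
\end{proof}

Now let $M$ and $\Omega$ be as in Theorem \ref{Main}. We identify an open subset of $\Omega$ with $B_1(0)\subset\H^n$, and choose $\theta$ equal to the Heisenberg form there. The statement of the Theorem does not depend on this choice. Let $S^1(M)$ be the Folland-Stein space, with norm $\N\cdot$. Since the CR Yamabe constant is positive, there is a $C^3$ neighborhood $\ci U$ of $J_0$, among the structures with the same Levi distribution, on which $\int uL_Ju$ is uniformly comparable to $\N u^2$.

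Fix disjoint balls $B_{4\rho}(\xi_1),\dots,B_{4\rho}(\xi_m)$ in $B_1(0)$, a compact set $\ci K\subset\ci P$, and a small $\kappa>0$. For large $\lambda$ put
$$g_i=(\xi_i,\lambda),\qquad\varrho=\lambda\rho,\qquad\e=\kappa\lambda^{-10}.$$
Thus $\e\varrho^{10}$ is small and independent of $\lambda$, while $\varrho^{-n}=o(\e)$ as $\lambda\to\infty$. Given $F_1,\dots,F_m\in\ci K$, define $f_i$ by $g_i^*f_i=\e\chi_\varrho F_i$, that is,
\begin{equation}\label{Bump}
 f_i(\xi_i\cdot\xi)=\kappa\,\chi_\rho(\xi)\,\lambda^{-12}F_i(\delta_\lambda\xi).
\end{equation}
We call $J\in\ci U$ \emph{admissible} if $J=J_{f_i}$ on $B_{4\rho}(\xi_i)$ for each $i$. Finally let
$$W=\sum_ig_{i*}(\chi_{\varrho/2}U),\qquad W_{i,Y}=g_{i*}(\chi_{\varrho/2}U_Y),$$
$$\ci E=\left\{v\in S^1(M):\int W^{\gamma-1}W_{i,Y}v=0\text{ for all }i,Y\right\}.$$
The space $S^1(M)$ is the direct sum of $\ci E$ and the span of the $W_{i,Y}$.

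\begin{proposition}\label{Reduction}
 For $\lambda$ large and every admissible $J$ there is $v\in\ci E$, depending continuously on $J$, with $\N v\lesssim\e$ and such that
 $$\Gamma(\phi)=\int\phi L_J(W+v)-r_n(W+v)_+^\gamma\phi$$
 vanishes for $\phi\in\ci E$. As $\lambda\to\infty$,
 \begin{equation}\label{Multipliers}
  \e^{-2}\,\Gamma(W_{i,Y})=-\Q(F_i,YF_i)+o(1).
 \end{equation}
 All the estimates are uniform in $F_1,\dots,F_m\in\ci K$ and in $J$.
\end{proposition}

\begin{proof}
 For $v\in S^1(M)$ write $v^i=\lambda^{-n}v\circ g_i$ on $B_{4\varrho}(0)$. The $L^{\gamma+1}$ norm of $v^i$ and the $L^2$ norm of $\nabla v^i$ are $O(\N v)$.

 \emph{Step 1.} We claim that $L_J-\gamma r_nW^{\gamma-1}:\ci E\to\ci E'$ has a uniformly bounded inverse. Since it is Fredholm of index zero, it is enough to exclude sequences with $\lambda\to\infty$, $v\in\ci E$, $\N v=1$ and images tending to zero.

 Along such a sequence the rescaled structures converge locally to $J_0$. A subsequence of $v^i$ converges weakly, and strongly in $L^2_{\rm loc}$, to some $v^i_\infty\in X$ with $\int U^{\gamma-1}U_Yv_\infty^i=0$ for all $Y$. If $\phi\in C_c^\infty(\H^n)$ satisfies the same conditions, then $g_{i*}\phi\in\ci E$ for $\lambda$ large, and so $\langle\ci Lv^i_\infty,\phi\rangle=0$. As $\ci LU_Y=0$, this gives $\ci Lv_\infty^i=0$, hence $v^i_\infty=0$. Since $U^{\gamma-1}\in L^{n+1}$, it follows that $\int W^{\gamma-1}v^2\to0$. Then $\int vL_Jv\to0$, which contradicts $J\in\ci U$.

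 \emph{Step 2.} The errors caused by the cut-off in the equations for $U$ and $U_Y$ are $O(\varrho^{-2n-2})$ and are supported in $B_{2\varrho}(0)\setminus B_\varrho(0)$. Their dual norm is therefore $O(\varrho^{-n})$. Together with Lemma \ref{Taylor} and \eqref{Integrable}, this shows that $L_JW-r_nW^\gamma$ has dual norm $O(\e)$.

 Let $\ci N(v)=(W+v)_+^\gamma-W^\gamma-\gamma W^{\gamma-1}v$. Since $1<\gamma<2$,
 $$|\ci N(v)-\ci N(v')|\lesssim(|v|+|v'|)^{\gamma-1}|v-v'|,\qquad|\ci N(v)|\lesssim W^{\gamma-2}v^2\ \text{ where }W>0.$$
 By the first inequality, the Sobolev embedding and Step 1, the contraction principle gives $v$ in a ball of radius $C\e$ of $\ci E$, continuously in $J$.

 \emph{Step 3.} It suffices to prove \eqref{Multipliers} along sequences with $\lambda\to\infty$, $F_i\to F$, and $v^i/\e\to\psi$ weakly, in $L^2_{\rm loc}$ and almost everywhere. Testing with $g_{i*}\phi$ as in Step 1, dividing by $\e$ and using $A_1^F(U,U_Y)=0$, we find $\psi=\psi^F$.

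 We now work in the rescaled coordinates. Write $A=A^{\e\chi_\varrho F_i}$, $W=\chi_{\varrho/2}U$ and $W'=\chi_{\varrho/2}U_Y$. Then
 \begin{align*}
  \Gamma(W_{i,Y})={}&\int(L_{J_0}W-r_nW^\gamma)W'+\int v^i(L_{J_0}-\gamma r_nW^{\gamma-1})W'\\
  &+A(W,W')+A(v^i,W')-r_n\int\ci N(v^i)W'.
 \end{align*}
 The first two terms are $O(\varrho^{-2n})$ and $O(\e\varrho^{-n})$, so both are $o(\e^2)$.

 On the support of $W$ the quantity $\e\jap^{10}$ is bounded, and it tends to zero pointwise. By Lemma \ref{Taylor}, \eqref{Integrable} and dominated convergence,
 $$A(W,W')=\e A_1^{F_i}(W,W')+\e^2A_2^F(U,U_Y)+o(\e^2),$$
 $$A(v^i,W')=\e^2A_1^F(\psi,U_Y)+o(\e^2).$$
 Since $A_1^{F_i}(U,U_Y)=0$, we have $A_1^{F_i}(W,W')=O(\varrho^{10-2n})=o(\e)$.

 Lastly, $|W'|\lesssim W$ gives $\e^{-2}|\ci N(v^i)W'|\lesssim U^{\gamma-1}(v^i/\e)^2$, and the right-hand side converges in $L^1$. Hence
 $$\e^{-2}\int\ci N(v^i)W'\to\frac{\gamma(\gamma-1)}2\int U^{\gamma-2}U_Y\psi^2.$$
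 Lemma \ref{Derivative} now yields \eqref{Multipliers}.
\end{proof}

\section{Construction of CR structures with large solutions}
So far we have only used $n>10$. The restriction $n\ge13$ comes from the next Proposition, which is proved in Appendix \ref{AppB}.

\begin{proposition}\label{Negative}
 Let $P=\operatorname{Re}(z_1^2\bar z_2^2)$. For every $n\ge13$ there is a real polynomial $\phi(|z|^2,t)$, even in $t$, such that $P\phi\in\ci P$ and $\Q(P\phi,Y_0(P\phi))<0$.
\end{proposition}

\begin{lemma}\label{Family}
 There are a basis $Y_0,\dots,Y_{2n+1}$ of the Lie algebra and a continuous family $F_\tau\in\ci P$, with $\tau\in I=[-1,1]^{2n+2}$, such that
 $$\pm\Q(F_\tau,Y_jF_\tau)>0\quad\text{whenever }\tau_j=\pm1.$$
\end{lemma}

\begin{proof}
 By \eqref{FormulaQ}, $\Q$ is invariant under unitary transformations of $z$ and under $(z,t)\mapsto(\bar z,-t)$. Say that a polynomial has \emph{type} $k$ if it is a sum of terms $H(z)\varphi(|z|^2,t)$ with $H$ harmonic and homogeneous of degree $k$. Different types have no irreducible $U(n)$-module in common, so they are $\Q$-orthogonal. The operators $Y_0$ and $Y_1$ preserve the type, while $Y_c$ maps type $k$ into types $k-1$ and $k+1$.

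 If a real harmonic polynomial $H(z)\in\ci P$ has a component $H'\ne0$ of bidegree $(p,q)$ with $p,q\ge2$, then $\Q(H)>0$. Indeed, the scalar product of $\hat H$ with $H'(\zeta')\in\ci H_{p,q}$ is
 $$\tfrac12\int|H'(\zeta')|^2(1-\omega)^{1-p}(1-\bar\omega)^{1-q},$$
 and expanding in powers of $\omega$ and $\bar\omega$ shows that this is positive.

 Let $P'=\operatorname{Re}(z_3^2\bar z_4^2)$ and $G=\operatorname{Re}\sum_jz_j^4\bar z_{j+1}^3$, with indices modulo $n$. For $c\neq0$ the harmonic polynomial $\de_cG$ has a nonzero component of bidegree $(4,2)$. So $\Q(\de_cG,\de_{c'}G)$ is a real scalar product on $\C^n$. Let $c_2,\dots,c_{2n+1}$ be an orthonormal basis for it, and put $Y_j=Y_{c_j}$. With $\phi$ from Proposition \ref{Negative}, define
 $$F_\tau=P\phi_\tau+\eta\Big(P'(t+\tau_1)+G+\sum_{j\ge2}\tau_j\de_{c_j}G\Big),\qquad\phi_\tau=\frac{1+\tau_0}2+\frac{1-\tau_0}2\phi.$$
 The symmetry $z_1\mapsto iz_1$ shows that $P\varphi$ and $P'\varphi'$ are orthogonal for all $\varphi,\varphi'$ depending on $(|z|^2,t)$. Using also the types and the parity in $t$, we obtain
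 \begin{align*}
  \Q(F_\tau,Y_0F_\tau)&=\Q(P\phi_\tau,Y_0(P\phi_\tau))+O(\eta^2),\\
  \Q(F_\tau,Y_1F_\tau)&=\eta^2\tau_1\Q(P'),\\
  \Q(F_\tau,Y_jF_\tau)&=\eta^2\tau_j\qquad(j\ge2).
 \end{align*}
 For the last line, note that $F_\tau$ has types $4,6,7$, while $Y_jF_\tau$ has types $3,5,6$. Since $\Q(P,Y_0P)=\Q(P)>0$, any small $\eta>0$ works.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
 Let $(m_k)$ be a sequence in which every positive integer occurs infinitely often. Choose pairwise disjoint balls $B_{4\rho_k}(\xi_{k,i})\subset B_{1/2}(0)$, for $k\ge1$ and $1\le i\le m_k$. Let $\boldsymbol\tau=(\tau_{k,i})$ range over the compact product of one copy of $I$ for each ball. Define $f_{k,i}$ by \eqref{Bump}, with parameters $\rho_k,\kappa_k,\lambda_k$ and polynomial $F_{\tau_{k,i}}$.

 The coefficients of $\lambda^{-12}F_\tau\circ\delta_\lambda$ are bounded for $\lambda\ge1$ and $\tau\in I$. Hence, given $N$ and $\epsilon_0>0$, we can fix $\kappa_k$ so small that
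 $$\sum_i\N{f_{k,i}}_{C^{N+k}}\le2^{-k}\epsilon_0$$
 for all $\boldsymbol\tau$ and all $\lambda_k\geq1$. Then $f=\sum_{k,i}f_{k,i}$ belongs to $C_c^\infty(B_1(0))$ and depends continuously on $\boldsymbol\tau$. For suitable $N$ and $\epsilon_0$, the structure $J_{\boldsymbol\tau}$, equal to $J_f$ on $B_1(0)$ and to $J_0$ elsewhere, lies in $\ci U$ and in the prescribed neighborhood of $J_0$. It is admissible for the $k$-th group of balls, for every $k$.

 Proposition \ref{Reduction} provides functions $u_k=W_k+v_k$ and functionals $\Gamma_k$, continuous in $\boldsymbol\tau$. Its estimates are uniform over admissible structures, so each $\lambda_k$ can be chosen independently of the others. By \eqref{Multipliers} and Lemma \ref{Family}, we can take it so large that
 $$\mp\Gamma_k(W_{i,Y_j})>0\quad\text{whenever }(\tau_{k,i})_j=\pm1.$$
 We also require that $\int|u_k|^{\gamma+1}$ differ from $m_k\operatorname{Vol}(S^{2n+1})$ by less than $1/k$, and that the integral of $|u_k|^{\gamma+1}$ over $B_{4\rho_k}(\xi_{k,1})$ be at least $\frac12\operatorname{Vol}(S^{2n+1})$.

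 The Poincar\'e-Miranda theorem states that a continuous map from a cube of $\R^d$ to $\R^d$ has a zero if, for each $j$, its $j$-th component has opposite signs on the two $j$-th faces. Apply it to the variables $\tau_{k,i}$ with $k\le k_0$, the others being set to zero. Letting $k_0\to\infty$ and using compactness, we find one $\boldsymbol\tau$ for which all the numbers $\Gamma_k(W_{i,Y_j})$ vanish. For $J=J_{\boldsymbol\tau}$ every $\Gamma_k$ is then identically zero, that is, $L_Ju_k=r_n(u_k)_+^\gamma$ weakly.

 Testing with the negative part gives $u_k\ge0$. Nonzero nonnegative solutions in $S^1(M)$ are smooth and positive \cite[Section 5]{JL1}. Since $\rho_k\to0$, the lower bound on $B_{4\rho_k}(\xi_{k,1})$ forces $\max u_k\to\infty$. The subsequence with $m_k=m$ is the required one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Sphere}]
 Apply the construction to the standard sphere, in the chart given by the Cayley transform. Then $J$ is equivalent to the structure of the image of \eqref{Embedding} under the holomorphic extension of that transform, with one point added. This is a $C^\infty$-small perturbation of the unit sphere, so it is strictly convex. On the standard sphere all solutions of \eqref{Yamabe} have the same volume \cite{JL2}, so $J$ is not equivalent to the standard structure.
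\end{proof}

\appendix
\section{The second variation}\label{AppA}
The variation formulas for the Webster curvature used below are known (see \cite{ACMY}). We derive them in order to fix the constants.

\begin{proof}[Proof of Proposition \ref{SecondVariation}]
 Suppose first that $f$ has compact support. We work on the sphere, with the fixed contact form $\theta_S$ and the path $J_{sf}$.

 Choose unitary frames along the path with $\dot Z_\alpha=E_{\alpha\beta}Z_\bb$. Then $E$ is symmetric and $\dot\theta^\alpha=-E_{\ba\bb}\theta^\bb$. Differentiate the structure equation
 $$d\theta^\alpha=\theta^\beta\wedge\omega_\beta{}^\alpha+A_{\ba\bb}\,\theta_S\wedge\theta^\bb,$$
 where $A_{\alpha\beta}$ is the torsion. Comparing components, and using that $\omega_\alpha{}^\alpha$ is imaginary, we get $\dot A_{\alpha\beta}=-E_{\alpha\beta,0}$ and
 $$\dot\omega_\alpha{}^\alpha=E_{\alpha\beta,\ba}\theta^\beta-E_{\ba\bb,\alpha}\theta^\bb+(E_{\ba\bb}A_{\alpha\beta}-E_{\alpha\beta}A_{\ba\bb})\theta_S.$$
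 We have $R=d\omega_\alpha{}^\alpha(Z_\beta,Z_\bb)$, and the variation of the frame does not contribute because $E$ is symmetric. Therefore
 $$\dot R=-E_{\alpha\beta,\ba\bb}-E_{\ba\bb,\alpha\beta}+in(E_{\ba\bb}A_{\alpha\beta}-E_{\alpha\beta}A_{\ba\bb}).$$
 The torsion vanishes at $s=0$, so there
 \begin{equation}\label{Variations}
  \dot R=-2\operatorname{Re}E_{\alpha\beta,\ba\bb},\qquad\frac12\int\ddot R=-in\int E_{\alpha\beta,0}E_{\ba\bb}.
 \end{equation}

 Next we identify $E$ at $s=0$. For a torsion-free contact form, the contact vector field $V$ with Hamiltonian $\varphi$ satisfies $[V,Z_\alpha]\equiv i\varphi_{\alpha\beta}Z_\bb$ modulo $T^{1,0}$, in a unitary frame. So \eqref{FirstVariation} says that $\dot Z\equiv-i[V,Z]$ for $Z\in T^{1,0}$, where $\theta(V)=f$. This statement does not involve the contact form, and $\theta_S(V)=\hat f$. Hence $E_{\alpha\beta}=\hat f_{\alpha\beta}$.

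 For $\varphi\in\ci H_{p,q}$ we have
 $$\varphi_0=i(p-q)\varphi,\qquad\varphi_{\alpha\ba}=-p(q+n)\varphi,\qquad\varphi_{\ba\alpha}=-q(p+n)\varphi.$$
 The pseudohermitian Ricci tensor is $n+1$ times the Levi form, so the commutation formulas give $\varphi_{\alpha\beta,0}=(\varphi_0)_{\alpha\beta}$ and
 $$\varphi_{\alpha\beta\ba}=\big(\varphi_{\ba\alpha}+i(n+1)\varphi_0+(n+1)\varphi\big)_\beta=-(p-1)(q+n+1)\varphi_\beta.$$
 Thus $\varphi_{\alpha\beta\ba\bb}=a_{pq}\varphi$. As $\hat f$ is real, \eqref{Variations} becomes
 $$\dot R=-\sum(a_{pq}+a_{qp})\hat f_{pq},\qquad\frac12\int\ddot R=\frac n2\sum(p-q)(a_{pq}-a_{qp})\N{\hat f_{pq}}^2.$$

 By conformal covariance, $A_1^f(U,U\varphi)=\int\dot R\varphi$ and $A_2^f(U,U)=\frac12\int\ddot R$, with the integrals taken on the sphere. Since $\dot R$ has no component with $p+q\le1$, we get $A_1^f(U,U_Y)=0$. By \eqref{Spectrum} and the identity $a_{pq}-a_{qp}=2(n+1)(p-q)D_{pq}$,
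 $$\Q(f)=\frac n{4(n+1)}\sum_{p+q\ge2}\frac{(a_{pq}+a_{qp})^2-(a_{pq}-a_{qp})^2}{D_{pq}}\N{\hat f_{pq}}^2,$$
 which is \eqref{FormulaQ}.

 Now let $F\in\ci P$ and $f=\chi_\varrho F$, with $\varrho\to\infty$. By Lemma \ref{Taylor} and \eqref{Integrable}, $A_1^f(U,\cdot)\to A_1^F(U,\cdot)$ in $X'$ and $A_2^f(U,U)\to A_2^F(U,U)$. So $A_1^F(U,U_Y)=0$ and $\Q(f)\to\Q(F)$. For the same reason $\Q((\chi_{\varrho'}-\chi_\varrho)F)\to0$ as $\varrho,\varrho'\to\infty$. Hence the components $(\hat f_{pq})_{p,q\ge2}$ form a Cauchy family for the norm on the right-hand side of \eqref{FormulaQ}. Their limit is $(\hat F_{pq})$, because $\hat f\to\hat F$ in $L^2$. This proves \eqref{FormulaQ} for $F$.
\end{proof}

\section{The quadratic form on polynomials}\label{AppB}
In this Appendix $x,y$ are nonnegative integers and $(a)_k=a(a+1)\cdots(a+k-1)$. We set
$$\mu=\frac{n+4}2,\qquad\epsilon=\frac1\mu,\qquad\Lambda=x+y+\epsilon xy,\qquad s=x-y,$$
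$$D=D_{x+2,y+2}=\mu(\Lambda+3)-2,\qquad w_x=\frac{(3)_x}{(n+2)_x},\qquad b_x=(x+1)(x+2\mu).$$
For a function $\pi(x,y)$ define $\X\pi$ by
\begin{align*}
 2(x+y+2\mu)\,\X\pi={}&b_x\pi(x+1,y)-b_{x-1}\pi(x-1,y)\\
 &+b_y\pi(x,y+1)-b_{y-1}\pi(x,y-1),
\end{align*}
noting that $b_{-1}=0$. Finally, with $w_*=\sum_xw_x=\frac{n+1}{n-2}$, put
$$\beta_n(\pi)=\sum_{x,y}\mathfrak m\,\pi\,\X\pi,\qquad\mathfrak m(x,y)=\frac{(x+y+2\mu)w_xw_y}{2w_*^2D}.$$

\begin{lemma}\label{Symbols}
 For every real polynomial $\pi(\Lambda)$ of degree at most $4$ there is a real polynomial $\phi(|z|^2,t)$, even in $t$, such that $P\phi\in\ci P$ and $\Q(P\phi,Y_0(P\phi))$ is a positive multiple of $\beta_n(\pi)$.
\end{lemma}

\begin{proof}
 On functions of the form $P(\zeta')\varphi(\omega)$, the $L^2$ product of the sphere is a constant multiple of that of the unit disc with weight $(1-|\omega|^2)^{2\mu-1}$. The disc polynomials
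 $$\Phi_{xy}=(1-|\omega|^2)^{1-2\mu}\,\de_{\bar\omega}^x\de_\omega^y(1-|\omega|^2)^{2\mu-1+x+y}$$
 form an orthogonal basis for this weight. The function $P\Phi_{xy}$ is the restriction of a polynomial of bidegree $(x+2,y+2)$, and it is orthogonal to those of bidegree $(x+1,y+1)$. Hence it lies in $\ci H_{x+2,y+2}$.

 For $j,k\ge1$ with $j+k\le6$, let $F_{jk}=P\sigma^{j-1}\bar\sigma^{k-1}$. Then $\hat F_{jk}=\frac12P(\zeta')(1-\omega)^{-j}(1-\bar\omega)^{-k}$. Integrate by parts, and use Gauss's summation theorem in the form
 $$\int_{|\omega|<1}\frac{(1-|\omega|^2)^{c-1}}{(1-\omega)^a(1-\bar\omega)^b}=\mathrm{const}\cdot\frac{\Gamma(c)\Gamma(c+1-a-b)}{\Gamma(c+1-a)\Gamma(c+1-b)}.$$
 The same integration by parts shows that $\N{\Phi_{xy}}^2$ is proportional to
 $$\frac{x!\,y!\,\Gamma(x+y+2\mu)^2}{(x+y+2\mu)\Gamma(x+2\mu)\Gamma(y+2\mu)}.$$
 Put $\nu=2\mu+1-j-k$. Up to a fixed constant, the coefficient of $\hat F_{jk}$ along the unit vector in the direction of $(-1)^{x+y}P\Phi_{xy}$ is therefore
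 $$\sqrt{\frac{(x+y+2\mu)\Gamma(x+2\mu)\Gamma(y+2\mu)}{x!\,y!}}\;\frac{\Gamma(\nu)\,(j)_x(k)_y}{\Gamma(x+2\mu+1-k)\Gamma(y+2\mu+1-j)}.$$

 For $F$ in the span of the $F_{jk}$, let its \emph{symbol} $\pi_F(x,y)$ be the ratio between the coefficient of $\hat F$ and that of $\hat F_{11}$. The symbol of $F_{jk}$ is
 $$\pi_{jk}=\frac{\Gamma(\nu)}{\Gamma(2\mu-1)\Gamma(j)\Gamma(k)}\prod_{i=1}^{j-1}(x+i)(y+2\mu-i)\prod_{i=1}^{k-1}(y+i)(x+2\mu-i).$$
 Since $(x+i)(y+2\mu-i)=\mu\Lambda+(\mu-i)s+i(2\mu-i)$, this is a real polynomial in $(\Lambda,s)$ of degree at most $j+k-2$. The symbol map is injective. By counting dimensions, the $\pi_{jk}$ form a basis of the polynomials of degree at most $4$ in $(\Lambda,s)$.

 A real polynomial in $\Lambda$ is symmetric in $x,y$, so its coefficients in this basis are real and symmetric in $j,k$. It is therefore the symbol of some $P\phi\in\ci P$ with $\phi$ real and even in $t$. Inserting the coefficient of $\hat F_{11}$ into \eqref{FormulaQ} gives, for real $F$ and $F'$ with real symbols,
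 $$\Q(F,F')=c\sum_{x,y}\mathfrak m\,\pi_F\pi_{F'},\qquad c>0.$$

 It remains to see that $\pi_{Y_0F}=\X\pi_F$. On one hand,
 $$Y_0F_{jk}=(j+k-1)F_{jk}-\tfrac{j-1}2F_{j-1,k}-\tfrac{k-1}2F_{j,k-1}.$$
 On the other hand, as rational functions,
 \begin{align*}
  &\frac{b_x\pi_{jk}(x+1,y)-b_{x-1}\pi_{jk}(x-1,y)}{\pi_{jk}(x,y)}=\frac{(x+j)(x+2\mu)^2}{x+2\mu+1-k}-\frac{x^2(x+2\mu-k)}{x+j-1}\\
  &\quad=(j+k-1)(2x+j+k-1)+\nu(2j-1)-\frac{\nu(k-1)^2}{x+2\mu+1-k}-\frac{\nu(j-1)^2}{x+j-1}.
 \end{align*}
 Add the same identity with $(x,j)$ and $(y,k)$ exchanged, and use
 $$\frac{\pi_{j-1,k}}{\pi_{jk}}=\frac{\nu(j-1)}{(x+j-1)(y+2\mu+1-j)}$$
 and its analogue in $k$. The result is $\X\pi_{jk}=(j+k-1)\pi_{jk}-\frac{j-1}2\pi_{j-1,k}-\frac{k-1}2\pi_{j,k-1}$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Negative}]
 By Lemma \ref{Symbols} it is enough to show that $\beta_n(\pi)<0$ for
 $$\pi=\begin{cases}\Lambda^4-65\Lambda^3+900\Lambda^2-3130\Lambda+1750&\text{if }n=13,\\ \Lambda^3-18\Lambda^2+67\Lambda-38&\text{if }14\le n\le17,\\ (3\Lambda-2)(\Lambda-4)&\text{if }n\ge18.\end{cases}$$

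 \emph{The cases $13\le n\le18$.} From the definition of $\X$,
 \begin{align*}
  \X1&=1,\qquad\X\Lambda=2\Lambda+1,\qquad\X\Lambda^2=3\Lambda^2+(2+\epsilon)\Lambda+1,\\
  \X\Lambda^3&=4\Lambda^3+(3+4\epsilon)\Lambda^2+(4+\epsilon)\Lambda+1-\epsilon(1-\epsilon)s^2,\\
  \X\Lambda^4&=5\Lambda^4+(4+10\epsilon)\Lambda^3+(10+4\epsilon+\epsilon^2)\Lambda^2+(4+2\epsilon)\Lambda+1\\
  &\quad+\epsilon^2s^2-\epsilon(4-4\epsilon-\epsilon^2)\Lambda s^2.
 \end{align*}
 So $\beta_n(\pi)$ is an explicit linear combination of the moments
 $$I_k=\sum\mathfrak m\Lambda^k,\qquad I_k'=\sum\mathfrak m\Lambda^ks^2.$$
 These satisfy
 \begin{equation}\label{Recurrence}
  I_{k+1}+(3-2\epsilon)I_k=\frac1{w_*^2}\sum_{x,y}\Big(1+\frac{x+y}{2\mu}\Big)w_xw_y\Lambda^k,
 \end{equation}
 and the same relation holds for $I'_k$ with an extra factor $s^2$ in the sum. The right-hand sides are rational numbers, given exactly by the case $x_0=0$ of the telescoping identity
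 \begin{equation}\label{Telescope}
  \sum_{x\ge x_0}(x+3)_kw_x=\frac{(x_0+n+1)(x_0+3)_k\,w_{x_0}}{n-2-k},\qquad k<n-2.
 \end{equation}
 Only $I_0$ and $I_0'$ have to be summed term by term. Their terms are nonnegative, and \eqref{Telescope} bounds their tails, because $\mathfrak m\le w_xw_y/(2w_*^2)$ and $s^2\le(x+3)_2+(y+3)_2$. Summing these two series and applying \eqref{Recurrence} gives the following moments, each with relative error less than $10^{-5}$.
 \begin{center}\small
 \begin{tabular}{c|cccccc}
  $n$&13&14&15&16&17&18\\ \hline
  $I_0$&0.322158&0.323389&0.324405&0.325254&0.325972&0.326586\\
  $I_1$&0.144622&0.131999&0.121396&0.112365&0.104581&0.0978028\\
  $I_2$&0.290358&0.251518&0.221177&0.196915&0.177134&0.160738\\
  $I_3$&0.866912&0.697972&0.576310&0.485666&0.416220&0.361761\\
  $I_4$&3.84925&2.83111&2.16400&1.70555&1.37814&1.13679\\
  $I_5$&24.7468&16.2992&11.3599&8.27448&6.24365&\\
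  $I_6$&228.213&130.930&81.5475&54.0627&37.6414&\\
  $I_7$&3065.46&&&&&\\
  $I_8$&62804.2&&&&&\\ \hline
  $I_0'$&0.209069&0.184929&0.165643&0.149903&0.136827&\\
  $I_1'$&0.543555&0.447924&0.377656&0.324328&0.282771&\\
  $I_2'$&2.18238&1.64061&1.27908&1.02643&0.843197&\\
  $I_3'$&13.1838&8.85957&6.28763&4.65585&3.56641&\\
  $I_4'$&117.272&&&&&\\
  $I_5'$&1546.33&&&&&\\ \hline
  $\beta_n(\pi)$&$-11930$&$-2.8$&$-23.0$&$-35.0$&$-43.5$&$-0.179$
 \end{tabular}
 \end{center}
 The resulting error in the last row is less than $500$ for $n=13$, less than $0.2$ for $14\le n\le17$, and less than $0.003$ for $n=18$. So $\beta_n(\pi)<0$ in all six cases. For $n=18$ we have more precisely $2w_*^2\beta_{18}(\pi)<-0.49$.

 \emph{The case $n>18$.} We compare with $n=18$. Summation by parts and the symmetry of $\pi$ give
 $$2w_*^2\beta_n(\pi)=\sum_{x,y}K_n\Pi_n,\qquad\Pi_n(x,y)=\pi(x,y)\pi(x+1,y),$$
 where
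 $$K_n(x,y)=\frac{(x+1)(x+n+4)w_xw_y}{D(x,y)}(1-\vartheta),\qquad\vartheta=\frac{x+3}{x+n+2}\,\frac{D(x,y)}{D(x+1,y)}<1.$$
 Treat $n\ge18$ as a real variable. The weight
 $$K_n(0,0)=\frac23+\frac8{3(3n+8)}-\frac3{n+2}+\frac3{2(n+3)}$$
 is increasing in $n$, and $\Pi_n(0,0)=-24$.

 All the other weights are decreasing in $n$. To see this, let $\ell=x+y\ge1$ and $\varkappa=\ell/(n+1+\ell)$. We have $D\le(\ell+3)(\mu+y)$, and $D(x,y)/D(x+1,y)$ increases with $n$. It follows that
 \begin{align*}
  \de_n\log(w_xw_y)&\le-\varkappa,\\
  \de_n\log\frac{x+n+4}D&\le\frac1{n+4}-\frac1{n+4+2y}\le\frac{2\varkappa}{n+4},\\
  \de_n\log(1-\vartheta)&\le\frac{x+3}{(n-1)(x+n+2)}\le\frac{4\varkappa}{n-1},
 \end{align*}
 and the sum of the three bounds is negative.

 The variable $\Lambda$ is nonincreasing in $n$, and $|\pi|$ is increasing on $[2,\frac73]$ and on $[4,\infty)$. Therefore $0\le\Pi_n\le\Pi_{18}$ when $\ell=1$, when $\ell\ge4$, and at $(2,0)$ and $(3,0)$. At all these points, and at $(0,0)$, we conclude that $K_n\Pi_n\le K_{18}\Pi_{18}$. Five points remain.
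 \begin{itemize}
  \item At $(1,1)$ and $(0,2)$ we have $0\le\Pi_n\le\frac{25}3\cdot7<\Pi_{18}+9$. The two weights $K_{18}$ add up to less than $0.027$.
  \item At $(2,1)$, $(1,2)$ and $(0,3)$ we have $\Pi_n\le0<\Pi_{18}+25$. The three weights $K_{18}$ add up to less than $0.0083$.
 \end{itemize}
 Hence $2w_*^2\beta_n(\pi)<-0.49+9\cdot0.027+25\cdot0.0083<0$.
\end{proof}

\end{document}
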